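# Two-colour Ramsey numbers of bounded-degree hypergraphs: a square root at the top of the tower

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every 3-uniform hypergraph with $n$ vertices and maximum degree $\Delta$ has two-colour Ramsey number at most $2^{2^{O(\sqrt\Delta\log^3\Delta)}}n$. The best previous bound was $2^{2^{O(\Delta)}}n$, which is sharp for four colours. If the Erdős–Hajnal–Rado conjecture is true, our top exponent is optimal up to the logarithmic factor. The result extends to every uniformity $k\ge3$ and gives a negative answer to the two-colour case of a question of Conlon, Fox and Sudakov. For hypergraphs with $e$ edges, we lower the top of the tower from $O(e^{1/2})$ to $e^{1/3+o(1)}$.

## 1. Introduction

A *$k$-graph* is a $k$-uniform hypergraph. The degree of a vertex is the number of edges containing it. Two vertices are *neighbours* if they lie in a common edge. Let $R(H;q)$ be the least $N$ such that every $q$-colouring of the complete $k$-graph $K_N^{(k)}$ contains a monochromatic copy of $H$, and put $R(H)=R(H;2)$. Let $\operatorname{tw}_1(x)=x$ and $\operatorname{tw}_{i+1}(x)=2^{\operatorname{tw}_i(x)}$. We write $\log$ for $\log_2$.

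### Previous results

Let $H$ have $n$ vertices and maximum degree $\Delta$. Cooley, Fountoulakis, Kühn and Osthus [8], and independently Nagle, Olsen, Rödl and Schacht [17], proved that $R(H)\le C(\Delta)n$ for 3-graphs. This was extended to all uniformities in [9, 16].

Conlon, Fox and Sudakov [6] proved $R(H;q)\le 2^{2^{O_q(\Delta\log\Delta)}}n$ for $k=3$, and $R(H;q)\le\operatorname{tw}_k(O_{k,q}(\Delta))n$ for $k\ge4$. Very recently, Draganić and Sudakov [10, Theorem 1.7] removed the logarithm for $k=3$. So the best known bound, also for two colours, is
$$R(H;q)\le \operatorname{tw}_k\big(O_{k,q}(\Delta)\big)\,n\qquad(k\ge3).\tag{1}$$

Conlon, Fox and Sudakov asked whether, for all $\Delta$ and all large $n$, some such $H$ has Ramsey number at least $\operatorname{tw}_k(c_k\Delta)n$. Bradač, Hunter and Sudakov [4] proved this for four colours, so (1) is sharp for $q\ge4$. The two-colour question is Problem 1.1 in the paper of Fan and Lin [14], who obtained the lower bound $\operatorname{tw}_{k-1}(c_k\Delta\log\log\Delta)n$.

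For $k$-graphs with $e$ edges and no isolated vertices, the best known bound is $R(H;q)\le\operatorname{tw}_k(O_{k,q}(\sqrt e))$. It is due to Conlon, Fox and Sudakov [6] for $k\ge4$ and to Bradač, Fox and Sudakov [3] for $k=3$. It too is sharp for $q\ge4$ [3, 6].

### New results

Neither bound is sharp for two colours.

**Theorem 1.** *For every $k\ge3$ there is a constant $C_k$ such that, for every $\Delta\ge2$, every $k$-graph $H$ with $n$ vertices and maximum degree at most $\Delta$ satisfies*
$$R(H)\le \operatorname{tw}_k\big(C_k\sqrt\Delta\,\log^3\Delta\big)\,n .$$
*In particular, $R(H)\le 2^{2^{O(\sqrt\Delta\log^3\Delta)}}n$ for 3-graphs.*

Thus the two-colour question of Conlon, Fox and Sudakov has a negative answer for every $k\ge3$.

**Theorem 2.** *For every $k\ge3$ there is a constant $C_k$ such that every $k$-graph $H$ with $e\ge2$ edges and no isolated vertices satisfies*
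$$R(H)\le\operatorname{tw}_k\big(C_k\,e^{1/3}\log^3e\big).$$

The clique $K_s^{(3)}$ has maximum degree $\binom{s-1}2$ and has $\binom s3$ edges. So for $k=3$, a top exponent $o(\sqrt\Delta)$ in Theorem 1, or $o(e^{1/3})$ in Theorem 2, would give $R(K_s^{(3)})\le2^{2^{o(s)}}$. This would disprove the conjecture of Erdős, Hajnal and Rado [11] that $R(K_s^{(3)})\ge2^{2^{cs}}$. We prove no new lower bound, and our argument does not cover three colours.

Both theorems follow from one statement about 3-graphs. A *$t$-fold homomorphism* from a $k$-graph $H$ to a $k$-graph $G$ assigns a $t$-element set $\Lambda(v)\subseteq V(G)$ to every $v\in V(H)$, subject to the following condition. For every edge $\{v_1,\dots,v_k\}$ of $H$ and all $a_i\in\Lambda(v_i)$, the vertices $a_1,\dots,a_k$ are distinct and form an edge of $G$. In particular, neighbours receive disjoint sets. The *size* of $\Lambda$ is $|\bigcup_v\Lambda(v)|$. We call $\Lambda$ red or blue if $G$ is that colour class of a colouring.

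**Theorem 3.** *There are absolute constants $\Delta_0$ and $C$ with the following property. For all integers $\Delta\ge\Delta_0$ and $m>2\Delta$ there is an integer $u$ with*
$$m\le u\le m^{C\sqrt\Delta\log^2\Delta}$$
*such that the following holds. Let $H$ be a 3-graph in which at most $3\sqrt\Delta$ vertices have degree greater than $\Delta$. Then every red/blue colouring of the triples of a set of $2^{u^4}$ vertices contains a blue $K_m^{(3)}$ or a red $m$-fold homomorphism of $H$ of size at most $u$.*

The number of vertices of $H$ is unrestricted here.

### Method and credit

Earlier proofs split $H$ into classes that meet each edge at most once. This can require about $\Delta$ classes. We use classes that merely contain no edge, of which $\Delta^{1/2+o(1)}$ suffice. We must then control triples with two vertices in one class and the third in another, for both orders of the two classes. Section 2 builds a chain of blocks in which both kinds of triple can be made red. Each block has a randomly chosen root, and all later blocks consist of clones of that root. Section 3 selects suitable blocks, and Sections 4 and 5 distribute $H$ among them. Section 6 turns homomorphisms into embeddings.

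We use several known ideas.

- Lemma 4 combines the Erdős–Rado argument [12] with Kővári–Sós–Turán counting, in the spirit of [7].
- Proposition 6 combines Erdős–Szekeres neighbourhood chasing with dependent random choice [15].
- Draganić and Sudakov [10] embed in rounds along a clique, arranging that each vertex is blocked in few rounds and placing a maximal independent set in each round. Section 5 uses the same principle, but needs far fewer rounds.
- The bookkeeping in Lemma 8 is standard for dependent random choice [6, 15].
- Treating the few vertices of large degree separately goes back at least to [1].

A different separation between two and four colours was found by Conlon, Fox and Rödl [5].

## 2. A chain of blocks

In Sections 2 and 3, $m$ is a sufficiently large integer and $y$ is an integer with $1\le y\le m$. Put
$$L=m^{5y},\qquad M=L^3,\qquad W=L^7,\qquad u=MW^2=L^{17}.$$
Fix a red/blue colouring $\chi$ of the triples of a set of $2^{u^4}$ vertices **with no blue $K_m^{(3)}$**.

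Let $Z$ be a set of vertices. A *block over $Z$* is a set $X$ of $W^2$ vertices, disjoint from $Z$, together with

- an ordered partition of $X$ into *levels* $\ell_1,\dots,\ell_W$, each of size $W$, and
- a colour $\phi(a,\ell_i)$ for every $i$ and every $a\in Z\cup\ell_1\cup\dots\cup\ell_{i-1}$,

such that $\chi(abc)=\phi(a,\ell_i)$ for all such $a$, all $b\in\ell_i$ and all $c\in\ell_{i+1}\cup\dots\cup\ell_W$.

A vertex $c\notin Z\cup X$ is a *clone* of $x\in X$ if $\chi(abc)=\chi(abx)$ for all distinct $a,b\in(Z\cup X)\setminus\{x\}$.

**Lemma 4.** *Let $Z$ and $V$ be disjoint sets with $|Z|\le u-W^2$ and $|V|\ge2^{4u^3}$. Then $V$ contains a block $X$ over $Z$ such that every $x\in X$ has at least $2^{-4u^3}|V|$ clones in $V$.*

*Proof.* We first show that every set $Q_1\subseteq V$ of size $2^{3u^2}$ contains a block over $Z$. Suppose that we have chosen $\ell_1,\dots,\ell_{i-1}$ and a set $Q_i$, from which all further levels will be taken, with $|Q_i|\ge2^{3uW(W-i+1)}$. The *type* of a pair $bc$ in $Q_i$ is the vector of colours $\chi(abc)$, where $a\in Z\cup\ell_1\cup\dots\cup\ell_{i-1}$. There are at most $2^u$ types.

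Fix $T\subseteq Q_i$ with $|T|=2^uW\le2^{2u}\le|Q_i|/2$. Every $c\in Q_i\setminus T$ forms pairs of a single type with some $W$ vertices of $T$. There are at most $2^{u+2uW}$ choices of the type and the $W$-set, so one choice works for at least $2^{-3uW}|Q_i|$ vertices $c$. Let $Q_{i+1}$ consist of these vertices, let $\ell_i$ be the $W$-set, and let the type define $\phi(\cdot,\ell_i)$. After $W$ steps we have a block.

By averaging, a uniformly random $W^2$-subset $X$ of $V$ can be made into a block with probability at least $\binom{2^{3u^2}}{W^2}^{-1}\ge2^{-3u^3}$.

Put $\theta=2^{-4u^3}$. Generate $X$ as a random sequence of distinct vertices, and condition on all entries except one, $x$. Then $x$ is uniform on a set of at least $|V|/2$ vertices. Classify these by the colours they form with the pairs in $(Z\cup X)\setminus\{x\}$. There are at most $2^{u^2}$ classes, and the other members of the class of $x$ are clones of $x$. If $x$ has fewer than $\theta|V|$ clones in $V$, its class has size less than $\theta|V|+1\le2\theta|V|$. This has probability at most $2^{u^2+2}\theta$. Since $W^2\,2^{u^2+2}\theta<2^{-3u^3}$, some $X$ has both required properties. ∎

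We now construct blocks $X_1,\dots,X_M$. Let $V_1$ be the whole vertex set. For $j=1,\dots,M$:

1. Apply Lemma 4 to $Z=X_1\cup\dots\cup X_{j-1}$ and $V_j$ to obtain $X_j$.
2. Choose a *root* $x_j\in X_j$ uniformly at random.
3. Let $V_{j+1}$ be the set of clones of $x_j$ in $V_j$.

Since $4M\le u$, we always have $|V_j|\ge2^{u^4-4u^3(j-1)}\ge2^{4u^3}$, as Lemma 4 requires.

Let $\Omega=X_1\cup\dots\cup X_M$, so $|\Omega|=u$. Order the $MW=L^{10}$ levels first by block and then within each block. Write $a\prec b$ if the level of $a$ strictly precedes the level $\ell$ of $b$, and in that case put $\phi(a,b)=\phi(a,\ell)$. We have three colour rules.

**(F1)** If $a\prec b\prec c$ and $b,c$ lie in the same block, then $\chi(abc)=\phi(a,b)$.

**(F2)** If $a\in X_i$, $b\in X_j$, $c\in X_l$ with $i<j<l$, and $x_j\prec b$, then $\chi(abc)=\phi(a,x_j)$.

**(F3)** If $a,b\in X_j$ with $x_j\prec a\prec b$, and $c$ lies in a later block, then $\chi(abc)=\phi(x_j,a)$.

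Rule (F1) is the definition of a block. In (F2) and (F3), $c$ is a clone of $x_j$, so $\chi(abc)=\chi(abx_j)$, and (F1) applies to the latter triple.

A *pattern* $\pi$ is an assignment of colours to at most $2m$ vertices of $\Omega$. Let $U(\pi)$ be the set of $b\in\Omega$ such that, for every $a$ in the domain of $\pi$, the vertex $b$ lies in a later block than $a$ and $\phi(a,b)=\pi(a)$. Put
$$A(\pi,j)=\{a\in U(\pi)\cap X_j:\ x_j\prec a\text{ and }\phi(x_j,a)\text{ is red}\}.$$
Both $U(\pi)$ and $A(\pi,j)$ are unions of levels. Call $j$ *usable for $\pi$* if $x_j\in U(\pi)$ and $|A(\pi,j)|\ge W^2/L^2$.

**Lemma 5.** *With positive probability, the following holds for every pattern $\pi$ with $|U(\pi)|>2u/L$. There is an index $j$, usable for $\pi$, such that at most $2u/L$ vertices of $U(\pi)$ lie in $X_1\cup\dots\cup X_j$.*

*Proof.* As each block is created, label its vertices by their positions in $[M]\times[W]\times[W]$. A pattern can then be specified, by positions, before the process starts. There are at most $(2u+1)^{2m}$ patterns. Fix one, $\pi$.

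The set $Y=U(\pi)\cap X_j$ is determined before $x_j$ is chosen. Call $j$ *rich* if $|Y|\ge W^2/L$. We claim that a rich index is usable with conditional probability at least $1/(2L)$.

For $x\in Y$, call $a\in Y$ a *red successor* of $x$ if $x\prec a$ and $\phi(x,a)$ is red. Let $Y'$ be the set of $x\in Y$ with fewer than $W^2/L^2$ red successors. Suppose that $|Y'|\ge W^2/(2L)$, which is at least $m(W+W^2/L^2)$. Repeatedly select an earliest remaining vertex of $Y'$, and delete its level and its red successors. This gives $a_1\prec\dots\prec a_m$ with $\phi(a_i,a_{i'})$ blue for all $i<i'$. By (F1) they form a blue $K_m^{(3)}$, a contradiction. Hence $|Y\setminus Y'|\ge W^2/(2L)$. Every choice $x_j\in Y\setminus Y'$ makes $j$ usable, which proves the claim.

So the probability that there are at least $L^2$ rich indices and the first $L^2$ of them are all unusable is at most $(1-1/(2L))^{L^2}\le\exp(-L/2)$. Since $m\le L^{1/5}$ and $u=L^{17}$, we have $(2u+1)^{2m}\exp(-L/2)<1$. Thus, with positive probability, this happens for no pattern.

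The blocks that are not rich contain at most $u/L$ vertices of $U(\pi)$ in total. Any $L^2$ blocks contain $L^2W^2=u/L$ vertices. Therefore, if $|U(\pi)|>2u/L$, there are at least $L^2$ rich indices, and a usable index among the first $L^2$ of them is as required. ∎

From now on, fix blocks and roots satisfying Lemma 5.

## 3. Selecting red blocks

**Proposition 6.** *Let $y_1,\dots,y_g$ be positive integers with sum $y$, and let $\sigma\ge g$ be an integer. There are indices $j_1<\dots<j_g$ and sets $A_i\subseteq X_{j_i}$, each a union of levels, with the following properties. Here $r_i=x_{j_i}$.*

*(a) For every $a\in A_i$, we have $r_i\prec a$ and $\phi(r_i,a)$ is red.*

*(b) Call a level admissible if it is contained in some $A_i$ or contains some $r_i$. For a set $S$ of levels, put*
$$C_i(S)=\{a\in A_i:\ \phi(a,\ell)\text{ is red for every }\ell\in S\text{ lying in a block later than }X_{j_i}\}.$$
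*Then every set $S$ of at most $\sigma$ admissible levels satisfies*
$$\sum_{i:\ |C_i(S)|<2mW}y_i<3\sigma .$$

*Proof.* We extend a pattern $\pi$, initially empty, by blue and red steps. We stop after $m$ blue steps or $g$ red steps.

A blue step will add one vertex to the domain of $\pi$ and retain at least a proportion $(1-1/m)^2$ of $U(\pi)$. The $i$th red step will add at most $y_i$ vertices and retain at least a proportion $m^{-2y_i}$. So the domain always has at most $m+y\le2m$ vertices, and
$$|U(\pi)|\ge(1-1/m)^{2m}m^{-2y}u\ge m^{-3y}u\ge 2mu/L .$$

To make a step, take the usable index $j$ given by Lemma 5. Put $A=A(\pi,j)$, and let $U'$ be the part of $U(\pi)$ lying in blocks later than $X_j$. Then $|U'|\ge(1-1/m)|U(\pi)|$.

*Blue step.* If some $a\in A$ has $\phi(a,b)$ red for fewer than $|U'|/m$ vertices $b\in U'$, choose one such $a$ and set $\pi(a)=\text{blue}$. This retains the required proportion.

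*Red step.* Otherwise we make the next red step, say the $i$th. Put $j_i=j$ and $A_i=A$. For $\mathbf a\in A^{y_i}$, let $f(\mathbf a)$ be the proportion of $b\in U'$ such that $\phi(a,b)$ is red for every entry $a$ of $\mathbf a$. By convexity, the average of $f$ is at least $m^{-y_i}$. Since $f\le1$, at least $\frac12m^{-y_i}|A|^{y_i}$ tuples satisfy $f(\mathbf a)\ge\frac12m^{-y_i}$. Choose one of these tuples uniformly at random. Call its entries the *anchors* of this step, and let $\pi$ assign red to each of them. The proportion retained is at least $\frac12(1-1/m)m^{-y_i}\ge m^{-2y_i}$.

Successive steps use strictly increasing block indices. Moreover, the roots and the sets $A$ of all subsequent steps lie in the current set $U(\pi)$. Hence, by (F2), the vertices chosen in blue steps form a blue clique. So there are fewer than $m$ blue steps, and the process always makes $g$ red steps. Property (a) holds by the definition of $A(\pi,j)$.

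For (b), fix any set $S$ of at most $\sigma$ levels of $\Omega$. The set $C_i(S)$ is determined before the anchors of the $i$th red step are drawn. Let $\mathcal E_i(S)$ be the event that $|C_i(S)|<2mW$ and all these anchors lie in $C_i(S)$. Given the past, its probability is at most
$$\frac{(2mW)^{y_i}}{\frac12m^{-y_i}(W^2/L^2)^{y_i}}\le\Big(\frac{4m^2L^2}{W}\Big)^{y_i}\le L^{-4y_i}.$$
So if $I\subseteq[g]$ and $\sum_{i\in I}y_i\ge3\sigma$, the probability that $\mathcal E_i(S)$ holds for all $i\in I$ is at most $L^{-12\sigma}$. There are at most $2^\sigma$ choices of $I$ and at most $(2L^{10})^\sigma$ choices of $S$. As $(4L^{-2})^\sigma<1$, some outcome satisfies
$$\sum_{i:\ \mathcal E_i(S)\text{ holds}}y_i<3\sigma\qquad\text{for every such }S.$$

Fix this outcome. Every admissible level in a block later than $X_{j_i}$ is contained in $U(\pi)$ just after the $i$th red step. Thus, if $S$ consists of admissible levels, the anchors of that step lie in $C_i(S)$. In that case $\mathcal E_i(S)$ holds whenever $|C_i(S)|<2mW$. This proves (b). ∎

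## 4. One round of the embedding

In Sections 4 and 5, $\Delta$ is sufficiently large, and
$$p=\frac1{10\sqrt\Delta},\qquad \kappa=\lceil20\ln\Delta\rceil .$$
In a 3-graph $H$, let $d(v,w)$ be the number of edges containing $v$ and $w$, with $d(v,v)=0$. For $P\subseteq V(H)$, put
$$\Gamma_v(P)=\{w\in P:\ vww'\in E(H)\text{ for some }w'\in P\}.$$

We use the lopsided local lemma of Erdős and Spencer [13] in its general form (see [2, Chapter 5]).

> Let $\mathcal E_1,\dots,\mathcal E_r$ be events, let $\sim$ be the adjacency relation of a graph on $[r]$, and let $\xi_1,\dots,\xi_r\in[0,1)$. Suppose that for every $i$ and every set $J\subseteq[r]\setminus\{i\}$ of non-neighbours of $i$,
> $$\mathbb P\Big(\mathcal E_i\cap\bigcap_{j\in J}\overline{\mathcal E_j}\Big)\le\mathbb P(\mathcal E_i)\,\mathbb P\Big(\bigcap_{j\in J}\overline{\mathcal E_j}\Big).\tag{2}$$
> If also $\mathbb P(\mathcal E_i)\le \xi_i\prod_{j\sim i}(1-\xi_j)$ for every $i$, then with positive probability no $\mathcal E_i$ occurs.

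**Lemma 7.** *Let $H$ be a 3-graph of maximum degree at most $\Delta$, and let $Q\subseteq V(H)$. Let $\mathcal Y$ be a family of subsets of $Q$ such that every vertex lies in at most $2\Delta$ of them. Then there is a set $P\subseteq Q$ such that:*

*(i) $P$ contains no edge of $H$;*

*(ii) $|P\cap Y|\ge p|Y|/2-\kappa$ for every $Y\in\mathcal Y$;*

*(iii) $|\Gamma_v(P)|\le2\kappa+6p\sum_{w\in P}d(v,w)$ for every $v\in V(H)$.*

*Proof.* Include each vertex of $Q$ in $P$ independently with probability $p$. We define three kinds of bad event.

For an edge $e$, let $\mathcal A_e$ be the event $e\subseteq P$. Its probability is at most $p^3$.

For a vertex $v$, let $G_v$ be the graph of pairs $ww'$ with $vww'\in E(H)$. The degree of $w$ in $G_v$ is $d(v,w)$, and $\sum_wd(v,w)\le2\Delta$. By a *star forest* we mean a collection of vertex-disjoint stars, each with a designated centre and at least one leaf. For a star forest $F\subseteq G_v$, put
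$$s(F)=(\text{number of leaves of }F)-3p\sum_{w\text{ a centre of }F}d(v,w).$$
Let $\mathcal B_v$ be the event that $V(F)\subseteq P$ for some star forest $F\subseteq G_v$ with $s(F)\ge\kappa$. Summing over the choices of the centres and their leaf sets gives
$$\mathbb P(\mathcal B_v)\le\sum_Fp^{|V(F)|}2^{s(F)-\kappa}\le2^{-\kappa}\prod_w\Big(1+p\,8^{-p\,d(v,w)}\big((1+2p)^{d(v,w)}-1\big)\Big).$$
Since $8>\exp(2)$, we have $8^{-pd}((1+2p)^d-1)\le1-\exp(-2pd)\le2pd$ for all $d\ge0$. Hence
$$\mathbb P(\mathcal B_v)\le2^{-\kappa}\exp(4p^2\Delta)\le2^{1-\kappa}.$$

For $Y\in\mathcal Y$ with $p|Y|\ge2\kappa$, let $\mathcal C_Y$ be the event $|P\cap Y|<p|Y|/2$. By Chernoff's bound, $\mathbb P(\mathcal C_Y)\le\exp(-p|Y|/8)$.

Suppose that no bad event occurs. Then (i) holds, and so does (ii), which is trivial when $p|Y|<2\kappa$. The graph induced by $G_v$ on $\Gamma_v(P)$ has no isolated vertices. A minimal set of edges covering its vertices is a spanning star forest $F$. At least half of the vertices of $F$ are leaves, and $s(F)<\kappa$. This gives (iii).

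It remains to avoid all bad events. The events $\mathcal A_e$ and $\mathcal B_v$ are increasing. They depend on the vertices of $e$ and on the neighbours of $v$, respectively. The event $\mathcal C_Y$ is decreasing and depends on the vertices of $Y$. Join two events if one is increasing, the other is decreasing, and these vertex sets intersect.

To check (2), condition on all vertices outside the set on which $\mathcal E_i$ depends. As a function of the remaining vertices, $\bigcap_{j\in J}\overline{\mathcal E_j}$ is monotone in the direction opposite to $\mathcal E_i$. By Harris's inequality, an increasing and a decreasing event in a product space are negatively correlated. Averaging over the conditioning gives (2).

Give $\mathcal A_e$, $\mathcal B_v$ and $\mathcal C_Y$ the weights $2p^3$, $2^{2-\kappa}$ and $\exp(-\kappa/8)\le\Delta^{-5/2}$, respectively. An increasing event has at most $4\Delta^2$ neighbours, and $(1-\Delta^{-5/2})^{4\Delta^2}\ge1/2$. So the required inequality holds for increasing events.

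The event $\mathcal C_Y$ is adjacent to at most $\Delta|Y|$ events $\mathcal A_e$ and at most $2\Delta|Y|$ events $\mathcal B_v$. Since $1-\xi\ge\exp(-2\xi)$ for $0\le\xi\le1/2$ and $4\Delta p^3=p/25$, the product over its neighbours is at least
$$\exp\big(-(4\Delta p^3+16\Delta2^{-\kappa})|Y|\big)\ge\exp(-p|Y|/16).$$
Finally, $\exp(-\kappa/8-p|Y|/16)\ge\exp(-p|Y|/8)$ because $p|Y|\ge2\kappa$. So the local lemma applies. ∎

## 5. Proof of Theorem 3

Put
$$h=\lceil4/p\rceil,\qquad D=2h\kappa,\qquad D'=4\kappa D,\qquad g=D+2D',\qquad \sigma=12\kappa D .$$
Note that $g\le9\kappa D$. Let $y_i=72\kappa$ for $D'<i\le D'+D$, and let $y_i=18$ for the other $i\in[g]$. Then
$$y=\sum_iy_i=216\kappa D=O(\sqrt\Delta\log^2\Delta).$$
In particular, $y\le m$ when $\Delta$ is large. Take $u=m^{85y}$, as in Section 2. Consider a colouring with no blue $K_m^{(3)}$, and apply Proposition 6.

Let $B$ be the set of vertices of $H$ of degree greater than $\Delta$. Let $H'$ be the subhypergraph induced on $V(H)\setminus B$.

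### The procedure

We place the vertices of $H$ in rounds $i=g,g-1,\dots,1$, in this order. The first $D'$ rounds form Stage 1, the next $D$ rounds form Stage 2, and the last $D'$ rounds form Stage 3.

Each unplaced vertex $v$ carries a set $S_v$ of admissible levels. Initially, $S_v$ consists of the levels of $r_1,\dots,r_g$. An unplaced vertex $v$ is *available* in round $i$ if $|C_i(S_v)|\ge2mW$, and *blocked* otherwise. Round $i$ has three steps.

1. Choose a set $P_i$ of available vertices by the rules given below. It will contain no edge of $H$, and it will satisfy $|P_i|\le1$ or $P_i\cap B=\emptyset$.
2. Place each $v\in P_i$ by choosing a level $\ell(v)\subseteq A_i$ and an $m$-element set $\Lambda(v)\subseteq\ell(v)\cap C_i(S_v)$. Vertices of $P_i$ that are neighbours in $H$ must receive different levels.
3. For every vertex $v$ that is still unplaced, add to $S_v$ the levels $\ell(w)$ with $w\in\Gamma_v(P_i)$.

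Step 2 is possible. A block has $W$ levels of size $W$, so if $|C_i(S_v)|\ge2mW$, then at least $m$ levels contain at least $m$ vertices of $C_i(S_v)$. A vertex outside $B$ has at most $2\Delta<m$ neighbours, so the levels can be chosen greedily.

**Claim.** *Suppose that at some moment $v$ is unplaced and $|S_v|\le\sigma$. Then $v$ has so far been blocked in fewer than $D/2$ rounds of Stage 2, and in fewer than $D'/2$ rounds of each other stage.*

Indeed, levels added to $S_v$ in round $i$ or afterwards lie in blocks no later than $X_{j_i}$, so they do not affect $C_i(S_v)$. Apply Proposition 6(b) to the current set $S_v$. It shows that the sum of $y_i$ over the rounds in which $v$ was blocked is less than $3\sigma=36\kappa D$. The claim follows from the choice of the $y_i$.

### Every vertex is placed

**Stage 1.** If some vertex of $B$ is available, let $P_i$ consist of one such vertex. Otherwise let $P_i=\emptyset$.

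No set $S_v$ changes in this stage. If some vertex of $B$ remained unplaced at its end, then by the Claim more than $D'/2\ge3\sqrt\Delta$ vertices of $B$ would have been placed. This is impossible, so all of $B$ is placed. From now on, for unplaced $v$, the set $\Gamma_v(P_i)$ is the same in $H$ as in $H'$.

**Stage 2.** Say that an available vertex is in *phase* $\lfloor a/h\rfloor$ if it has been available in exactly $a$ previous rounds of Stage 2. For $v\in V(H')$ and $f\ge0$, let $Y^i_{v,f}$ be the set of $H'$-neighbours of $v$ that are available and in phase $f$ in round $i$. For fixed $i$, every vertex lies in at most $2\Delta$ of these sets. Obtain $P_i$ by applying Lemma 7 to $H'$, the set of available vertices, and these sets.

The sets $P_i$ are disjoint and $\sum_wd(v,w)\le2\Delta$. So Lemma 7(iii) shows that, throughout this stage,
$$|S_v|\le g+2\kappa D+12p\Delta\le\sigma .\tag{3}$$

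Fix $v\in V(H')$. Let $n_f$ be the number of its $H'$-neighbours that are available in at least $fh$ rounds of Stage 2. Every vertex counted by $n_{f+1}$ belongs to $Y^i_{v,f}$ for $h$ values of $i$. On the other hand, the sets $P_i\cap Y^i_{v,f}$ are disjoint, and their members are counted by $n_f$. Summing Lemma 7(ii) over the $D$ rounds gives
$$n_f\ge\sum_i|P_i\cap Y^i_{v,f}|\ge\frac{ph}2\,n_{f+1}-\kappa D\ge2n_{f+1}-\kappa D .$$
Since $n_0\le2\Delta$, induction gives $n_f\le\kappa D+2\Delta2^{-f}$. As $2\Delta2^{-\kappa}<1$, we obtain $n_\kappa\le\kappa D$.

By (3) and the Claim, every vertex that is unplaced after Stage 2 was available in more than $D/2=h\kappa$ of its rounds. Hence every vertex of $H'$ now has at most $\kappa D$ unplaced $H'$-neighbours.

**Stage 3.** Let $P_i$ be a maximal set of available vertices, no two of which are neighbours in $H'$.

No set $S_v$ changes in this stage, so (3) continues to hold. Suppose that $v$ is never placed. By the Claim, it is available in more than $D'/2=2\kappa D$ rounds of Stage 3. By maximality, one of its $H'$-neighbours is placed in each of these rounds. But it had at most $\kappa D$ unplaced $H'$-neighbours, a contradiction.

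### Every edge is red

Let $vww'$ be an edge of $H$ with $v\in P_i$, $w\in P_{i'}$ and $w'\in P_{i''}$, where $i\le i'\le i''$. The three indices are not all equal. Let $a\in\Lambda(v)$, $b\in\Lambda(w)$ and $c\in\Lambda(w')$. These vertices lie in three different levels. There are three cases.

- **$i<i'<i''$.** By Proposition 6(a) we have $r_{i'}\prec b$, so (F2) gives $\chi(abc)=\phi(a,r_{i'})$. This is red, because the level of $r_{i'}$ belongs to $S_v$ and $a\in C_i(S_v)$.
- **$i<i'=i''$.** We may assume that $b\prec c$. By (F1), $\chi(abc)=\phi(a,\ell(w))$. The vertex $v$ was unplaced after round $i'$ and $w\in\Gamma_v(P_{i'})$, so $\ell(w)$ was added to $S_v$ in that round. Hence this colour is red.
- **$i=i'<i''$.** We may assume that $a\prec b$. By (F3) and Proposition 6(a), $\chi(abc)=\phi(r_i,a)$ is red.

Thus $\Lambda$ is a red $m$-fold homomorphism of $H$. Its image lies in $\Omega$, so its size is at most $u$. ∎

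## 6. From homomorphisms to embeddings

**Lemma 8.** *Let $k\ge3$ and $N_0\ge u\ge d+1\ge2$. Let $H$ be an $n$-vertex $k$-graph in which every vertex has at most $d$ neighbours. Suppose that every red/blue colouring of $K^{(k)}_{N_0}$ admits a monochromatic $(d+1)$-fold homomorphism of $H$ of size at most $u$. Then*
$$R(H)\le2^{6u^k}N_0^u\,n.$$

*Proof.* Colour the $k$-subsets of a set $V$ of size $N=2^{6u^k}N_0^un$. Choose $z=(z_1,\dots,z_u)\in V^u$ uniformly at random.

With probability at least $1/2$, the entries of $z$ are distinct. Given this, averaging over the $N_0$-subsets of $V$ shows that the set of entries contains a monochromatic $(d+1)$-fold homomorphism of $H$ with probability at least $N_0^{-u}$. There are at most $2^{u^k}$ colourings of the $k$-subsets of $[u]$. So one such colouring $\chi_0$ has both of the following properties:

- it admits a monochromatic, say red, $(d+1)$-fold homomorphism $\Lambda$ of $H$;
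- with probability at least $\varepsilon=2^{-u^k-1}N_0^{-u}$, the tuple $z$ has distinct entries and induces $\chi_0$.

Call such a tuple a *template*. Put
$$\tau=2^{3u^k},\qquad \theta=\frac{\varepsilon}{4\tau(2d)^d},\qquad \lambda=\frac{2d}\theta .$$
Since $(2d)^d\le2^{u^2}$, we have $\theta N/2\ge n$.

Order $V(H)$, and let $N^-(v)$ be the set of earlier neighbours of $v$. For $z\in V^u$ and a partial map $\psi$ from $V(H)$ to $V$, put
$$T_w(z,\psi)=\{z_i:i\in\Lambda(w)\}\cup\{\psi(w)\},$$
omitting $\psi(w)$ if it is undefined.

For $\psi:N^-(v)\to V$, let $E_v(z,\psi)$ be the set of $x\in V$ with the following property. For every edge $\{v,w_1,\dots,w_{k-1}\}$ of $H$ and all $a_j\in T_{w_j}(z,\psi)$, the set $\{x,a_1,\dots,a_{k-1}\}$ is a red $k$-set. Call $\psi$ *dangerous for $v$* if
$$|E_v(z,\psi)|<\theta N\qquad\text{and}\qquad z_i\in E_v(z,\psi)\ \text{ for all }i\in\Lambda(v).$$
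Let $\beta_v(z)$ be the proportion of maps $N^-(v)\to V$ that are dangerous for $v$.

Neighbours have disjoint sets $\Lambda$, so $E_v(z,\psi)$ does not depend on the $d+1$ entries $z_i$ with $i\in\Lambda(v)$. Exposing these entries last gives $\mathbb E\,\beta_v(z)\le\theta^{d+1}$.

The function $\beta_v$ is determined by the following data: the numbers of neighbours and of earlier neighbours of $v$, the link of $v$ on its ordered set of neighbours, and the values of $\Lambda$ on $v$ and its neighbours. So the number of distinct functions $\beta_v$ is at most
$$(d+1)^2\,2^{d^{k-1}}\,2^{u(d+1)}\le\tau .$$
By Markov's inequality, the probability that some $\beta_v(z)$ exceeds $2\tau\theta^{d+1}/\varepsilon=\lambda^{-d}/2$ is at most $\varepsilon/2$. We can therefore fix a template $z$ with $\beta_v(z)\le\lambda^{-d}/2$ for all $v$.

Now embed the vertices of $H$ in order by an injective map $\psi$, maintaining two conditions.

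1. For every edge $\{w_1,\dots,w_k\}$ of $H$ and all $a_j\in T_{w_j}(z,\psi)$, the set $\{a_1,\dots,a_k\}$ is a red $k$-set.
2. If $w$ is unembedded and has $j$ embedded neighbours, then at most a proportion $\lambda^{j-d}/2$ of the maps $N^-(w)\to V$ that agree with $\psi$ are dangerous for $w$.

Both hold initially, by the choice of $z$. Let $v$ be the next vertex, and let $\psi'$ be the restriction of $\psi$ to $N^-(v)$. By condition 2, $\psi'$ is not dangerous for $v$. By condition 1, $z_i\in E_v(z,\psi')$ for all $i\in\Lambda(v)$. Hence $|E_v(z,\psi')|\ge\theta N$.

Any choice of $\psi(v)$ in this set preserves condition 1. For each of the at most $d$ later neighbours of $v$, Markov's inequality shows that at most $N/\lambda$ choices violate condition 2. At least $\theta N-dN/\lambda=\theta N/2\ge n$ choices remain, so one of them is unused.

At the end, condition 1 shows that $\psi$ is a red embedding of $H$. ∎

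## 7. Proofs of Theorems 1 and 2

We use the following standard lemma of Erdős and Rado [12]. For $k\ge4$ and $s\ge2$, every red/blue colouring of the $k$-subsets of a set of size $2^{s^k}$ has a sequence of $s$ vertices on which the colour of a $k$-set depends only on its first $k-1$ vertices. (Choose the vertices one at a time. After each choice, keep a largest class of remaining vertices that form the same colours with all $(k-1)$-sets chosen so far. The total loss is a factor of at most $2^{s+\binom s{k-1}}$.)

Define $F_3(s)=s$ and $F_k(s)=2^{F_{k-1}(s)^k}$ for $k\ge4$. Iterating the lemma gives the following statement, which is trivial for $k=3$.

> **(ER)** For every red/blue colouring of the $k$-subsets of a set of size $F_k(s)$, there are an $s$-set $V'$ and a red/blue colouring $\chi'$ of its triples such that every $k$-subset of $V'$ has the same colour as one of its triples.

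If $s\le\operatorname{tw}_3(x)$ with $x\ge1$, then $F_k(s)\le\operatorname{tw}_k(O_k(x))$.

For a $k$-graph $H$, let $H^*$ be the 3-graph on $V(H)$ consisting of all triples contained in edges of $H$. In the setting of (ER), a $t$-fold homomorphism of $H^*$ that is monochromatic under $\chi'$ is also a monochromatic $t$-fold homomorphism of $H$. Likewise, a monochromatic copy of $H^*$ gives a monochromatic copy of $H$. Below we take $\Delta$ and $\Delta_0$ to be integers.

**Proof of Theorem 1.** Put
$$d=(k-1)\Delta,\qquad \Delta^*=\max(\Delta_0,k^2\Delta),\qquad m=(\Delta^*+1)^2 .$$
Every vertex has at most $d$ neighbours in $H$, and the same neighbours in $H^*$. The maximum degree of $H^*$ is at most $\Delta^*$. Take $u$ from Theorem 3, applied with $\Delta^*$ and $m$. Then $u\le2^x$ for some $x=O_k(\sqrt\Delta\log^3\Delta)$.

Both outcomes of Theorem 3 give a monochromatic $(d+1)$-fold homomorphism of $H^*$ of size at most $u$. In the red case, shrink each set $\Lambda(v)$. In the blue case, greedily colour $V(H)$ with $d+1$ colours so that neighbours get different colours. Then assign disjoint $(d+1)$-subsets of the blue clique to the colour classes. This is possible because $(d+1)^2\le m\le u$.

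By (ER), the hypothesis of Lemma 8 holds with $N_0=F_k(2^{u^4})\le\operatorname{tw}_k(O_k(x))$. Since $k\ge3$ and $u\le2^x$,
$$R(H)\le2^{6u^k}N_0^u\,n\le\operatorname{tw}_k(O_k(x))\,n .\qquad ∎$$

**Proof of Theorem 2.** The 3-graph $H^*$ has at most $e^*=\binom k3e$ edges and at most $ke$ vertices. Put
$$\Delta=\max\big(\Delta_0,\lceil(e^*)^{2/3}\rceil\big),\qquad m=ke+2\Delta .$$
At most $3e^*/\Delta\le3\sqrt\Delta$ vertices of $H^*$ have degree greater than $\Delta$. So Theorem 3 applies, with $\log u=O_k(e^{1/3}\log^3e)$.

A blue $K_m^{(3)}$ contains $H^*$. A red $m$-fold homomorphism also gives a copy of $H^*$: since $m\ge|V(H^*)|$, we can greedily choose distinct representatives of the sets $\Lambda(v)$. By (ER),
$$R(H)\le F_k\big(2^{u^4}\big)\le\operatorname{tw}_k\big(O_k(e^{1/3}\log^3e)\big).\qquad ∎$$
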